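\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\nt}[1]{\|#1\|_{\T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Optimal smoothness for H\"older continuity of spectral measures]{Optimal Smoothness for H\"older Continuity of Spectral Measures of Multi-frequency Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Diophantine frequency of exponent $\tau$ and a potential that is small in a Besov space of order $2\tau$, we prove that the spectral measures satisfy $\mu(X)\le C|X|^{1/2}$ for all Borel sets and all phases. The order $2\tau$ is optimal: in $C^{2\tau}$ the estimate fails even for intervals, and below $2\tau$ eigenvalues appear. For almost every frequency in $\T^d$, the estimate holds for all small $C^s$ potentials if and only if $s>2d$.
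\end{abstract}
\maketitle

\section{\textbf{Introduction}}

Let $d\ge1$. Given a frequency $\alpha\in\T^d$, a phase $\theta\in\T^d$ and a potential $V\in C^0(\T^d,\R)$, we study the operator
\begin{equation}
(H_{V,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n
\end{equation}
on $\ell^2(\Z)$. The coupling constant is absorbed in $V$. The frequency is Diophantine: $\alpha\in{\rm DC}_d(\kappa,\tau)$ means that
$$
\nt{k\cdot\alpha}\ge\kappa|k|^{-\tau}\quad\text{for all }k\in\Z^d\setminus\{0\},
$$
where $\nt{x}=\dist(x,\Z)$ and $|k|=\max|k_i|$. Dirichlet's theorem forces $\tau\ge d$.

Let $\mu_\theta$ be the sum of the spectral measures of the sites $0$ and $1$. Up to a factor $2$, its average over $\theta$ is the measure defined by the integrated density of states (IDS). A modulus of continuity for $\mu_\theta$, uniform in $\theta$, therefore passes to the IDS. It is also much harder to obtain, since a single eigenvalue destroys it. Avila and Jitomirskaya \cite{aj} proved that $\mu_\theta(I)\le C|I|^{1/2}$ for all intervals $I$ when $d=1$ and $V$ is small and analytic. Zhao \cite{zhao} proved the same for every $d$, with a smallness condition that depends on $\alpha$.

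We determine how much smoothness this estimate needs, and we replace intervals by arbitrary Borel sets. For $1\le p<\infty$ put
$$
[V]_p=\sum_{m\ge0}2^{2\tau m}\Big(\sum_{2^m\le|k|<2^{m+1}}|\widehat V(k)|^p\Big)^{1/p}.
$$

\begin{Theorem}\label{main}
Let $\tau\ge d$ and $1\le p<\infty$. There are $c,C>0$, depending only on $d,\tau,p$, such that if $\alpha\in{\rm DC}_d(\kappa,\tau)$ and $[V]_p\le c\kappa^2$, then
$$
\mu_\theta(X)\le C|X|^{1/2}
$$
for every Borel set $X\subset\R$ and every $\theta\in\T^d$.
\end{Theorem}

\begin{Remark}
$[V]_2$ is the seminorm of the Besov space $B^{2\tau}_{2,1}$. So the theorem covers small potentials in $B^{2\tau}_{\infty,1}$, and in $H^s$ or $C^s$ for any $s>2\tau$. Taking $p$ large, it is even enough that $\sup_k|k|^s|\widehat V(k)|$ be small for some $s>2\tau$. In particular, for such potentials the spectrum is purely absolutely continuous for every phase, the density of $\mu_\theta$ is in weak $L^2$, and the IDS is $\frac12$-H\"older. The exponent $\frac12$ is sharp already for $V=0$.
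\end{Remark}

Neither the order $2\tau$ nor the $\ell^1$ summation over $m$ can be relaxed.

\begin{Theorem}\label{sharp}
Let $\tau\ge d$, and let $\alpha$ be Diophantine (of any exponent) with
\begin{equation}\label{type}
\liminf_{|k|\to\infty}|k|^\tau\nt{k\cdot\alpha}<\infty .
\end{equation}
Let $\epsilon>0$.
\begin{enumerate}
\item[(a)] For every $q>1$ there is $V$ with $\|V\|_{C^{2\tau}}+\|V\|_{B^{2\tau}_{\infty,q}}<\epsilon$ such that $\sup_I\mu_0(I)|I|^{-1/2}=\infty$, the supremum being over intervals.
\item[(b)] For every $0<s<2\tau$ there is $V\in C^\infty(\T^d,\R)$ with $\|V\|_{C^s}<\epsilon$ such that $H_{V,\alpha,\theta}$ has an eigenvalue for some $\theta$.
\end{enumerate}
\end{Theorem}

Every $\alpha$ satisfies \eqref{type} with $\tau=d$, and almost every $\alpha$ is Diophantine of every exponent $\tau>d$. This gives a complete answer on the scale $C^s$.

\begin{Corollary}
For almost every $\alpha\in\T^d$ the following holds. The measures $\mu_\theta$ are $\frac12$-H\"older for all $\theta$ and all $V$ in some neighborhood of $0$ in $C^s(\T^d,\R)$ if and only if $s>2d$.
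\end{Corollary}

\begin{Remark}
The potentials in Theorem \ref{sharp} depend on $\epsilon$; we do not construct one $V$ all of whose small multiples are counterexamples. We also do not decide whether the spectrum stays purely absolutely continuous for small potentials in $C^{2\tau}$.
\end{Remark}

Let us place these results among earlier ones. For small analytic potentials, the KAM approach of Dinaburg and Sinai \cite{ds} was extended to all energies by Eliasson \cite{el}, and Hadj Amor \cite{amor} deduced from it that the IDS is $\frac12$-H\"older. For individual spectral measures, Liu and Yuan \cite{ly} extended \cite{aj} to some Liouville frequencies, and Li, You and Zhou \cite{lyz} described the local scaling of $\mu_\theta$. Avila and Jitomirskaya asked whether their bound holds for all measurable sets. Wang and Zhou \cite{wz} recently proved that it does for analytic subcritical operators with one Diophantine frequency, by showing that the density lies below a summable series of square-root singularities. Theorem \ref{main} answers the question for any number of frequencies and in finite smoothness. It does not contain the result of \cite{wz}, which is not perturbative.

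For small $C^k$ potentials with $k$ large, the $\frac12$-H\"older continuity of the IDS is due to Cai, Chavaudret, You and Zhou \cite{ccyz}, the interval estimate for $\mu_\theta$ to Sun and Wang \cite{sw}, and pure absolute continuity to Cai \cite{cai}. The lowest order we know of in this line of work is $k>14\tau+2$, in the reducibility theorem of Cai, Lv and Wang \cite{clw}. Wang and You \cite{wy} obtained absolutely continuous spectrum for certain very rough potentials with a special Fourier structure. In the other direction, Damanik and Gorodetski \cite{dg} constructed small potentials of low regularity with point spectrum, and Bourgain \cite{bo} showed that slow frequencies produce point spectrum at small coupling. Theorem \ref{sharp} plays the role that the counterexamples of Herman \cite{he} and Cheng and Wang \cite{cw} play for invariant tori.

Our iteration removes resonances by rotations, as in \cite{mp,el}. It converges only linearly, in the manner of R\"ussmann and P\"oschel \cite{po} (see \cite{cm} for cocycles). To lose no derivatives, we rescale the constant part at every step by exactly the amount that the current scale requires. We then bound the distribution of the size of the conjugacy as a function of the rotation number. This replaces the power-law subordinacy estimates of \cite{aj,zhao}.

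Section 2 contains preliminaries. Section 3 carries out the iteration, and Sections 4 and 5 prove Theorems \ref{main} and \ref{sharp}. The single KAM step is proved in the Appendix.

\section{\textbf{Preliminary}}

We identify $\R^2$ with $\C$ and write $(a,b)$ for the real matrix $z\mapsto az+b\bar z$. Its norm is $|a|+|b|$ and its determinant is $|a|^2-|b|^2$. It is \emph{conformal} if $b=0$. For a matrix function $M=(a,b)$ with Fourier modes in $\frac12\Z^d$, set
$$
\|M\|_{q,h}=\|e^{h|k|}\widehat a(k)\|_{\ell^q}+\|e^{h|k|}\widehat b(k)\|_{\ell^q}.
$$
By Young's inequality, $\|MM'\|_{q,h}$ and $\|M'M\|_{q,h}$ are at most $\|M\|_{1,h}\|M'\|_{q,h}$. For $k\in\Z^d$ let $R_k(\theta)=(e^{\pi ik\cdot\theta},0)$, so that $\|R_k\|_{1,h}=e^{h|k|/2}$.

\subsection{Spectral measures}
Let $\mu^0_\theta$ be the spectral measure of the site $0$. Then $\mu_\theta=\mu^0_\theta+\mu^0_{\theta+\alpha}$, and the IDS $N$ is the continuous function with $dN=\int\mu^0_\theta\,d\theta$. We use the following standard facts; see \cite{df}.
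\begin{enumerate}
\item[(S1)] For open $X$, $\mu^0_\theta(X)$ is lower semicontinuous in $(V,\theta)\in C^0\times\T^d$.
\item[(S2)] The singular part of $\mu^0_\theta$ gives no weight to the set of $E$ for which all solutions of $H_{V,\alpha,\theta}u=Eu$ are bounded.
\item[(S3)] The spectrum does not depend on $\theta$. If $E$ belongs to it, then for some $\theta$ there is a real solution with $|u_0|=\sup_n|u_n|=1$.
\end{enumerate}
For (S3), Johnson's theorem gives a nonzero bounded solution at some phase, and one takes a limit of its translates.

\subsection{Cocycles and the rotation number}
The Schr\"odinger cocycle is
$$
S_E^V(\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix}.
$$
It maps $(u_0,u_{-1})$ to $(u_1,u_0)$. Conjugating a cocycle $A$ by $B$ means passing to $B(\cdot+\alpha)^{-1}AB$.

For a continuous $A:\T^d\to GL^+(2,\R)$ homotopic to a constant, let $\varrho(A)\in\T$ be twice the fibered rotation number \cite{jm,df}. It is continuous in $A$. If $B$ is homotopic to $R_n$ in $PGL^+(2,\R)$, then
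\begin{equation}\label{deg}
\varrho(A)=\varrho(B(\cdot+\alpha)^{-1}AB)+n\cdot\alpha .
\end{equation}
We have $\varrho(E):=\varrho(S_E^V)=-N(E)$ mod $1$. Hence $\varrho$ pushes $dN$ forward to Lebesgue measure on $\T$. For constant matrices, $\varrho((a,0))=\frac1\pi\arg a$, and $\varrho(A)=0$ if $A$ has real eigenvalues.

\subsection{The $m$-functions and the density}
Let $G_\theta$ be the Borel transform of $\mu^0_\theta$. The density of the absolutely continuous part of $\mu^0_\theta$ is $f(E,\theta)=\frac1\pi\Im G_\theta(E+i0)$. The next formula is a form of a well-known identity from Kotani theory.

\begin{Proposition}\label{density}
Let $\mathcal G\subset\R$ be a Borel set. Suppose that for each $E\in\mathcal G$ we have $\varrho(E)\notin\Z^d\cdot\alpha$, and that some $B_E\in C^0(\T^d,SL(2,\R))$ conjugates $S_E^V$ to a constant rotation. Then for almost every $E\in\mathcal G$,
$$
f(E,\theta)+f(E,\theta-\alpha)=\frac1{2\pi}\|B_E(\theta)\|_{HS}^2\quad\text{for almost every }\theta .
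$$
\end{Proposition}

\begin{proof}
For $\Im z>0$ let $u^\pm$ be the solutions that are $\ell^2$ at $\pm\infty$, and put $m^\pm(z,\theta)=u^\pm_{-1}/u^\pm_0$. Then $\pm m^\pm$ are Herglotz functions and $G_\theta=1/(m^--m^+)$. For almost every $E$, the boundary values of $m^\pm$ exist for almost every $\theta$. They define invariant sections of the projective action of $S^V_E$, with values in the closed upper and lower half-planes.

Apply $B_E^{-1}$ and map these half-planes to the unit disc, sending $\pm i$ to $0$. Each section becomes a bounded function with $\zeta(\theta+\alpha)=e^{2\pi ix}\zeta(\theta)$, where $x\notin\Z^d\cdot\alpha$. Comparing Fourier coefficients gives $\zeta=0$. So $m^+=\overline{m^-}$ is the slope of the vector $B_E(\theta)(1,i)^T$, and
$$
\Im G_\theta=\frac1{2\Im m^+}=\frac{B_{11}^2+B_{12}^2}2 .
$$
By the conjugacy equation, the second row of $B_E(\theta)$ has the same length as the first row of $B_E(\theta-\alpha)$.
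\end{proof}

\subsection{Linear algebra}
For a real matrix $A$ write
$$
A^\circ=A-\tfrac12(\operatorname{tr}A)I=(i\beta(A),\nu(A)),\qquad\beta(A)\in\R .
$$
Thus $\|A^\circ\|=|\beta|+|\nu|$ and $\det A^\circ=\beta^2-|\nu|^2$. If $\det A\ge\frac12$, the following two facts are elementary:
\begin{equation}\label{rot1}
\nt{\varrho(A)}\le\max(\det A^\circ,0)^{1/2}\le\|A^\circ\|,
\end{equation}
\begin{equation}\label{rot2}
\nt{\varrho(A')-\varrho(A)}\le\|A'-A\|\quad\text{if $A$ is conformal and }\|A'-A\|\le\tfrac1{10}.
\end{equation}

At a scale $\delta>0$, we say that $A$ has \emph{type E} if $\det A^\circ\ge\delta^2/4$, \emph{type H} if $\det A^\circ\le-\delta^2/4$, and \emph{type P} otherwise. We call $A$ \emph{$\delta$-balanced} if it satisfies $\nu=0$ in type E, $\beta=0$ in type H, and $\|A^\circ\|\le\delta$ in type P.

\begin{Lemma}\label{balance}
Given $A$ and $\delta>0$, put $\lambda=\|A^\circ\|\,|\det A^\circ|^{-1/2}$ in types E and H, and $\lambda=\max(1,\|A^\circ\|/\delta)$ in type P. There is a positive symmetric $D\in SL(2,\R)$ with $\|D\|^2=\lambda$ such that $A'=D^{-1}AD$ is $\delta$-balanced, $\|A'\|\le\|A\|$ and $\|A'^\circ\|=\|A^\circ\|/\lambda$. Moreover,
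\begin{equation}\label{lam1}
\lambda\le1+4\min(|\beta(A)|,|\nu(A)|)/\delta,
\end{equation}
\begin{equation}\label{lam2}
\|A^\circ\|\le3|\nu(A)|\quad\text{if $A$ has type P and }\lambda>1 .
\end{equation}
\end{Lemma}

\begin{proof}
In a suitable orthonormal basis, $A^\circ=\left(\begin{smallmatrix}0&u\\v&0\end{smallmatrix}\right)$ with $|u|=\|A^\circ\|$ and $|u|-|v|=2\min(|\beta|,|\nu|)$. Take $D={\rm diag}(\lambda^{1/2},\lambda^{-1/2})$, which replaces $(u,v)$ by $(u/\lambda,v\lambda)$. In all cases $|v|\lambda\le|u|/\lambda$. So the Hilbert--Schmidt norm does not increase, and since the determinant is unchanged, neither does the operator norm.

In types E and H, the new entries have equal moduli, and $\lambda-1\le(|u|-|v|)/|uv|^{1/2}$. This gives \eqref{lam1}. In type P with $\lambda>1$ we have $|v|<|u|/4$, so $|u|\le\frac83\min(|\beta|,|\nu|)$. This gives both \eqref{lam1} and \eqref{lam2}.
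\end{proof}

\section{\textbf{Quantitative almost reducibility}}

Throughout this section we assume the hypotheses of Theorem \ref{main}. After a shift of the energy, $\widehat V(0)=0$. Our goal is the following statement.

\begin{Proposition}\label{red}
There is a Borel function $\Psi:\T\to[1,\infty]$, infinite on $\Z^d\cdot\alpha$, with
\begin{equation}\label{weak}
|\{\Psi>t\}|\le C/t\quad\text{for all }t>0,
\end{equation}
and with the following property. If $\Psi(\varrho(E))<\infty$, then some $B\in C^0(\T^d,SL(2,\R))$ conjugates $S^V_E$ to a constant rotation and satisfies
\begin{equation}\label{ratio}
\sup_\theta\|B(\theta)\|^6\le C\,\Psi(\varrho(E))\Big(\int\|B(\theta)\|^2d\theta\Big)^2 .
\end{equation}
\end{Proposition}

\subsection{The iteration}
Fix a power of two $Q\ge2^8$ with $16e^{-\sqrt Q/2}\le Q^{-3\tau}$. For $j\ge0$ set
$$
h_j=Q^{-j},\qquad K_j=Q^{j+1/2},\qquad\delta_j=\kappa Q^{-\tau(j+3)}.
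$$
Then
\begin{equation}\label{sep}
\nt{k\cdot\alpha}\ge Q\delta_j\quad\text{for }0<|k|\le Q^{j+2}.
\end{equation}
Let $V_j$ be the truncation of $V$ to the modes $|k|<Q^j$, so that $V_0=0$. Let $\sigma_j$ be the $\ell^p$ norm of the Fourier coefficients of $V_{j+1}-V_j$. Define
$$
v_j=30Q^{3\tau}\sum_{i\ge0}Q^{-\tau|i-j|}\sigma_i\delta_i^{-2},\qquad w_j=v_j\delta_j^2 .
$$
Then
\begin{equation}\label{w}
Q^{-3\tau}w_j\le w_{j+1}\le\tfrac12w_j,\qquad30\sigma_j\le w_{j+1},\qquad\sum_jv_j\le\varepsilon,
\end{equation}
where $\varepsilon$ is as small as we wish if the constant $c$ of Theorem \ref{main} is small. Below, constants depend only on $d,\tau,p$, and $\varepsilon$ is chosen last. Since $\|V\|_{C^0}\le1$, we have $\varrho(E)=0$ for $|E|>3$. So we fix $|E|\le3$.

Put $\tilde A_{-1}=S^0_E$. Let $D_0$ be given by Lemma \ref{balance} for $\tilde A_{-1}$ at scale $\delta_0$, and put $B_0=D_0$, $A_0=D_0^{-1}\tilde A_{-1}D_0$, $F_0=0$. Suppose that we have reached
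$$
B_j(\cdot+\alpha)^{-1}S_E^{V_j}B_j=A_j+F_j,
$$
with $A_j$ constant and $\delta_j$-balanced. The type of $A_j$ always refers to the scale $\delta_j$. Write
$$
\lambda_j=\|D_j\|^2,\qquad\Lambda_j=\lambda_0\cdots\lambda_j,\qquad g_j=\Lambda_jw_j .
$$
Proposition \ref{step} of the Appendix, with $(\delta,K,h,h',g)=(\delta_j,K_j,h_j,h_{j+1},g_j)$, provides $k_j$, $Y_j$ and $\tilde A_j$. Let $D_{j+1}$ be given by Lemma \ref{balance} for $\tilde A_j$ at scale $\delta_{j+1}$, and put
$$
A_{j+1}=D_{j+1}^{-1}\tilde A_jD_{j+1},\qquad B_{j+1}=B_j(I+Y_j)R_{k_j}D_{j+1}.
$$

\begin{Lemma}\label{iter}
The iteration is defined for all $j$, and
\begin{equation}\label{ind}
\|F_j\|_{p,h_j}\le g_j,\qquad\Lambda_j\delta_j\le32,\qquad\|B_j^{\pm1}\|_{1,h_j}\le2\Lambda_j^{1/2}.
\end{equation}
In particular $g_j\le32v_j\delta_j$ and $\|Y_j\|_{1,h_j}\le Cv_j$. Furthermore:
\begin{enumerate}
\item[(i)] If $A_j$ has type E or H, then $\lambda_{j+1}\le1+Cv_j$. If also $k_j=0$, then $A_{j+1}$ has the same type as $A_j$.
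\item[(ii)] If $A_j$ has type P, then $k_j=0$. The bound $\lambda_{j+1}\le(1+Cv_j)\delta_j/\delta_{j+1}$ holds if $A_{j+1}$ has type P, and twice this bound holds otherwise.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\|\tilde A_{-1}\|\le4$, we have $\Lambda_0\delta_0\le8$, and \eqref{ind} holds for $j=0$. Assume \eqref{ind} up to $j$. At step $i$ the norm of the constant part grows by at most $g_i$, its determinant changes by $O(g_i)$, and $\sum_{i\le j}g_i\le32\varepsilon$. So $\|A_j\|\le5$ and $\det A_j\ge\frac12$, and Proposition \ref{step} applies.

If $A_j$ has type E then $|\nu(\tilde A_j)|\le g_j$, and if it has type H then $|\beta(\tilde A_j)|\le g_j$. So \eqref{lam1} bounds $\lambda_{j+1}$. When $k_j=0$, the other component of $\tilde A_j^\circ$ has modulus at least $\delta_j/2-g_j$, and the type persists. This proves (i). In type P we have $\|\tilde A_j^\circ\|\le\delta_j+g_j$, and (ii) follows from the formula for $\lambda$.

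Consider the quantity that equals $\Lambda_j\delta_j$ in type P and $\frac12\Lambda_j\delta_j$ in the other types. By (i) and (ii), it grows by a factor of at most $1+Cv_j$ at step $j$. Hence $\Lambda_{j+1}\delta_{j+1}\le32$. The bound on $B_{j+1}^{\pm1}$ follows by multiplying the norms of its factors, since $\sum_i\|Y_i\|_{1,h_i}\le C\varepsilon$ and $h_{j+1}\sum_{i\le j}K_i\le2Q^{-1/2}$.

Finally, $F_{j+1}$ consists of the conjugated error of Proposition \ref{step} and the conjugate of $S_E^{V_{j+1}}-S_E^{V_j}$. By \eqref{w} and the choice of $Q$,
$$
\|F_{j+1}\|_{p,h_{j+1}}\le2\lambda_{j+1}\big(2e^{-\sqrt Q/2}+Cv_j\big)g_j+4e\Lambda_{j+1}\sigma_j\le\Lambda_{j+1}w_{j+1}.\qedhere
$$
\end{proof}

Put $n_j=k_0+\dots+k_{j-1}$ and $x=\varrho(E)$.

\begin{Lemma}\label{rotation}
We have $B_j(\cdot+\alpha)^{-1}S^V_EB_j-A_j\to0$ uniformly, and
\begin{equation}\label{xi}
\nt{x-\varrho(A_j)-n_j\cdot\alpha}\le4\delta_j .
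\end{equation}
If $A_j$ has type P or $k_j\ne0$, then $\nt{x-n_{j+1}\cdot\alpha}\le5\delta_j$.
\end{Lemma}

\begin{proof}
As $\tau\ge d$, we have $Q^{jd}\delta_j\le1$. By H\"older's inequality, $\|F_j\|_{1,0}\le CQ^{jd}g_j\le Cv_j$ and
$$
\Lambda_j\|V-V_j\|_{C^0}\le C\delta_j^{-1}\sum_{i\ge j}Q^{id}\sigma_i\le C\sum_{i\ge j}v_i .
$$
This proves the convergence. The $A_j$ lie in a compact subset of $GL^+(2,\R)$, so \eqref{deg} and the continuity of $\varrho$ give $\xi_j:=\varrho(A_j)+n_j\cdot\alpha\to x$.

The increment $\nt{\xi_{j+1}-\xi_j}$ is at most $g_j$ in type E, by \eqref{rot2}. It is zero in type H, and at most $3\delta_j$ in type P, by \eqref{rot1}. Summing the increments gives \eqref{xi}. In the last assertion, both cases imply $\nt{\varrho(A_j)-k_j\cdot\alpha}\le\delta_j$.
\end{proof}

\subsection{Growth between two resonances}
From now on, $x\notin\Z^d\cdot\alpha$. By Lemma \ref{iter}(i) and \eqref{xi}, type H never occurs, and every run of consecutive matrices of type P is finite.

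Let $j_1<j_2<\cdots$ be the steps with $k_j\ne0$, and put $j_0=-1$. If $j_m$ is the last term of this sequence, put $j_{m+1}=\infty$ and $\delta_\infty=0$. Write
$$
n^{(m)}=n_{j_m+1},\qquad\Delta_m=\nt{x-n^{(m)}\cdot\alpha},
$$
so that $n^{(0)}=0$. For $m\ge1$ we have
\begin{equation}\label{nm}
|n^{(m)}|\le Q^{j_m+1},\qquad\Delta_m\le5\delta_{j_m}.
\end{equation}
If also $j_{m+1}<\infty$, then $\nt{k_{j_{m+1}}\cdot\alpha}\le\Delta_m+\Delta_{m+1}\le10\delta_{j_m}$. So \eqref{sep} gives
\begin{equation}\label{lac}
|k_{j_{m+1}}|>Q^{j_m+2}\ge Q|k_{j_m}| .
\end{equation}

By Lemma \ref{iter}, there is $l_m$ with $j_m\le l_m<j_{m+1}$ such that $A_j$ has type P for $j_m<j\le l_m$ and type E for $l_m<j\le j_{m+1}$. Set
$$
\hat D_m=D_{j_m+1}\cdots D_{l_m+1},\qquad L_m=\lambda_{j_m+1}\cdots\lambda_{l_m+1}.
$$
Every $D_{j+1}$ that does not appear in these products satisfies $\|D_{j+1}-I\|\le\lambda_{j+1}-1\le Cv_j$. In particular, $\Lambda_{j_m}\le2L_0\cdots L_{m-1}$.

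\begin{Lemma}\label{block}
For all $m\ge0$ we have $\|\hat D_m\|^2\ge cL_m$. Moreover,
$$
L_0\le\frac C{\Delta_0+\delta_{j_1}},\qquad L_m\le1+\frac{Cw_{j_m}L_0\cdots L_{m-1}}{\Delta_m+\delta_{j_{m+1}}}\quad(m\ge1).
$$
\end{Lemma}

\begin{proof}
Write $j=j_m$ and $l=l_m$. We may assume $L_m>1$. Let $i\in[j,l]$ be the first index with $\lambda_{i+1}>1$. If $i=l$, then $\hat D_m=D_{l+1}$ and the first claim is clear.

Suppose that $i<l$. For $i<r\le l$ put $P_r=D_{i+1}\cdots D_r$ and $\pi_r=\lambda_{i+1}\cdots\lambda_r$. By Lemma \ref{balance} and induction on $r$, we have $\|A_r^\circ\|=\delta_r$ for $i<r\le l$, and $\lambda_{r+1}=(1+O(v_r))\delta_r/\delta_{r+1}$ for $i<r<l$. Hence
\begin{equation}\label{pi}
\tfrac12\|\tilde A_i^\circ\|\le\pi_r\delta_r\le2\|\tilde A_i^\circ\| .
\end{equation}
In the identity
$$
P_lA_l^\circ P_l^{-1}=\tilde A_i^\circ+\sum_{i<r<l}P_r(\tilde A_r-A_r)^\circ P_r^{-1},
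$$
the sum has norm at most $\sum_r\pi_rg_r\le64\varepsilon\|\tilde A_i^\circ\|$. Therefore $\|P_l\|^2\delta_l\ge\frac12\|\tilde A_i^\circ\|\ge\frac14\pi_l\delta_l$. Since $\lambda_{l+1}\le C$, the first claim follows.

Now let $m\ge1$. We have $D_r=I$ for $j<r\le i$, so \eqref{w} gives $|\nu(\tilde A_i)|\le g_j+\dots+g_i\le2g_j$. If $i=l$, then \eqref{lam1} gives $L_m\le1+Cg_j/\delta_l$. If $i<l$, then \eqref{lam2} gives $\|\tilde A_i^\circ\|\le6g_j$, and \eqref{pi} gives $L_m\le Cg_j/\delta_l$. It remains to note that $g_j\le2w_jL_0\cdots L_{m-1}$, and that $\Delta_m+\delta_{j_{m+1}}\le6\delta_l$ by Lemma \ref{rotation}.

Finally let $m=0$. If $l\ge0$, then $L_0=\Lambda_{l+1}\le C/\delta_l$, and again $\Delta_0+\delta_{j_1}\le6\delta_l$. If $l=-1$, then $A_0$ has type E and $L_0\le4(\det A_0^\circ)^{-1/2}$. In this case \eqref{rot1} and \eqref{xi} give $\Delta_0+\delta_{j_1}\le11(\det A_0^\circ)^{1/2}$.
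\end{proof}

\begin{Lemma}\label{conv}
If $\prod_mL_m<\infty$, then some $B\in C^0(\T^d,SL(2,\R))$ conjugates $S_E^V$ to a constant rotation. For a constant $c_0>0$ it satisfies
$$
\sup\|B\|^2\le C\prod_mL_m,\qquad\int\|B\|^2\ge c\prod_m\max(1,c_0L_m).
$$
\end{Lemma}

\begin{proof}
The maps $\hat B_j=B_jR_{-n_j}$ are $\Z^d$-periodic, and
$$
\hat B_{j+1}=\hat B_j\cdot R_{n_j}(I+Y_j)R_{-n_j}\cdot R_{n_{j+1}}D_{j+1}R_{-n_{j+1}}.
$$
Since $\sum(\lambda_j-1)<\infty$, they converge uniformly to some $\hat B$ with $\frac12\le\det\hat B\le2$ and $\sup\|\hat B\|^2\le C\prod L_m$. For infinitely many $j$ the matrix $A_j$ is conformal. For these $j$, Lemma \ref{rotation} shows that $\hat B_j$ conjugates $S^V_E$ to $e^{\pi in_j\cdot\alpha}A_j+o(1)$. So $\hat B$ conjugates $S_E^V$ to a constant conformal matrix, and $B=\hat B/\sqrt{\det\hat B}$ conjugates it to a constant rotation.

For the lower bound, let $l_m<j\le j_{m+1}$ and write
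$$
B_j=T_0R_{k_{j_1}}T_1\cdots R_{k_{j_m}}T_m .
$$
Here $T_r$ is the product $\hat D_r$ with some factors $I+Y_i$ and some of the remaining $D_{i+1}$ inserted. Let $\hat D_r=(a_r,b_r)$. Then $|a_r|\ge|b_r|$ and $|a_r|\ge\max(1,\frac12\|\hat D_r\|)$. By Lemma \ref{block},
$$
\|T_r-\hat D_r\|_{1,0}\le\eta_r|a_r|,\qquad\text{where }\sum_r\eta_r\le C\varepsilon .
$$

Represent $(a,b)$ by the complex matrix $\left(\begin{smallmatrix}a&b\\\bar b&\bar a\end{smallmatrix}\right)$. This respects products and makes $R_k$ diagonal. Let $|M|_\infty$ be the largest modulus of an entry of $M$. For constant complex matrices $M_0,\dots,M_m$, the $(1,1)$ entry of $M_0R_{k_{j_1}}M_1\cdots R_{k_{j_m}}M_m$ is a sum of $2^m$ exponentials with frequencies $\frac12\sum_r\pm k_{j_r}$. These frequencies are distinct, by \eqref{lac}. So each Fourier coefficient of that entry has modulus at most $\prod|M_r|_\infty$. When $M_r=\hat D_r$ for all $r$, the coefficient at $n_j/2$ equals $\prod a_r$.

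Now expand $T_r-\hat D_r=\sum_nM_{r,n}e^{2\pi in\cdot\theta}$, where $\sum_n|M_{r,n}|_\infty\le2\eta_r|a_r|$. The coefficient at $n_j/2$ of the $(1,1)$ entry of $B_j$ then has modulus at least
$$
\Big(2-\prod_{r\le m}(1+2\eta_r)\Big)\prod_{r\le m}|a_r|\ge\frac12\prod_{r\le m}|a_r| .
$$
This coefficient is the mean of the $(1,1)$ entry of $\hat B_j$. Let $j\to\infty$ and use $|a_r|^2\ge\max(1,c_0L_r)$.
\end{proof}

\subsection{Distribution of the growth}
Choose $C_0\ge1$ such that $L^3\max(1,c_0L)^{-2}\le1+C_0(L-1)$ for all $L\ge1$, and put
$$
\Phi_m=\prod_{r<m}\big(1+C_0(L_r-1)\big).
$$
Then $L_0\cdots L_{m-1}\le\Phi_m$. If $\sup_m\Phi_m<\infty$, Lemma \ref{conv} applies and gives
\begin{equation}\label{ratio2}
\sup\|B\|^6\le C\Big(\sup_m\Phi_m\Big)\Big(\int\|B\|^2\Big)^2 .
\end{equation}
By Lemma \ref{block}, there is a constant $C_1\ge1$ such that
\begin{equation}\label{rec}
\Phi_1\le\frac{C_1}{\Delta_0+\delta_{j_1}},\qquad\Phi_{m+1}\le\Phi_m+\frac{C_1w_{j_m}\Phi_m^2}{\Delta_m+\delta_{j_{m+1}}}\quad(m\ge1).
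\end{equation}

\begin{Lemma}\label{dist}
For every $t\ge1$ there is an open set $Z_t\subset\T$, independent of $E$, such that $|Z_t|\le C/t$ and $\sup_m\Phi_m\le4C_1t$ whenever $x\notin Z_t$.
\end{Lemma}

\begin{proof}
We first build a majorant that does not depend on $E$. In what follows, an index $(j,n)$ is either $(-1,0)$, or satisfies $j\ge0$ and $|n|\le Q^{j+1}$. Put $c_{-1,0}=C_1$, and define recursively for $j\ge0$
$$
\phi_j(y)=\sum_{i<j}\sum_n\frac{c_{i,n}}{\nt{y-n\cdot\alpha}+\delta_j},\qquad c_{j,n}=36C_1w_j\,\phi_j(n\cdot\alpha)^2 .
$$
Let $\mathcal M_j=\sum_{i<j}\sum_nc_{i,n}$. The points $n\cdot\alpha$ with $|n|\le Q^{j+1}$ are $\delta_j$-separated, so Minkowski's inequality gives
\begin{equation}\label{mink}
\sum_{|n|\le Q^{j+1}}\phi_j(n\cdot\alpha)^q\le C(\mathcal M_j/\delta_j)^q\quad\text{for }q=\tfrac32\text{ and }q=2 .
\end{equation}
With $q=2$ this yields $\mathcal M_{j+1}\le\mathcal M_j+Cv_j\mathcal M_j^2$. Hence $\mathcal M_j\le2C_1$ for all $j$, if $\varepsilon$ is small.

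We claim that whenever $m\ge1$ and $j_m<\infty$,
\begin{equation}\label{maj}
\Phi_m\le\phi_{j_m}(x)\le6\phi_{j_m}(n^{(m)}\cdot\alpha).
\end{equation}
The second inequality follows from \eqref{nm}. The first holds for $m=1$ by \eqref{rec}. If it holds for $m$, then \eqref{rec} gives
\begin{equation}\label{maj2}
\Phi_{m+1}\le\phi_{j_m}(x)+\frac{c_{j_m,n^{(m)}}}{\Delta_m+\delta_{j_{m+1}}},
\end{equation}
and the right side is at most $\phi_{j_{m+1}}(x)$ when $j_{m+1}<\infty$. This proves the claim.

Let $J\ge0$ be the least index with $\delta_J\le1/t$. Let $Z_t$ be the union, over all $(j,n)$, of the open arcs with center $n\cdot\alpha$ and radius
$$
\frac{c_{j,n}}t\quad\text{if }j<J,\qquad\frac{72C_1^2w_j\min(\phi_j(n\cdot\alpha),t)^2}{t\,(t\delta_j)^{1/4}}\quad\text{if }j\ge J .
$$
Using $\min(\phi,t)^2\le t^{1/2}\phi^{3/2}$ and \eqref{mink}, we get
$$
|Z_t|\le\frac{4C_1}t+\frac Ct\sum_{j\ge J}v_j(t\delta_j)^{1/4}\le\frac Ct .
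$$

Suppose that $x\notin Z_t$, and let $m\ge0$ be the largest index with $j_m<J$. If $m=0$, then $\Phi_1\le C_1/\Delta_0\le t$. If $m\ge1$, then $\phi_{j_m}\le2C_1/\delta_{j_m}\le2C_1t$, and \eqref{maj2} gives $\Phi_{m+1}\le3C_1t$.

Now let $r>m$, put $j=j_r\ge J$, and assume that $\Phi_r\le4C_1t$. By \eqref{maj}, $\Phi_r\le6C_1\min(\phi_j(n^{(r)}\cdot\alpha),t)$. So \eqref{rec} and the definition of $Z_t$ give
$$
\Phi_{r+1}-\Phi_r\le\tfrac12C_1t\,(t\delta_j)^{1/4}.
$$
Since $\sum_{j\ge J}(t\delta_j)^{1/4}\le2$, these increments add up to at most $C_1t$. By induction, $\Phi_r\le4C_1t$ for all $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{red}]
Put $\Psi=\infty$ on $\Z^d\cdot\alpha$, and $\Psi(x)=\inf\{2^i:\ i\ge0,\ x\notin Z_{2^i}\}$ elsewhere. Lemma \ref{dist} gives \eqref{weak}. Together with \eqref{ratio2}, it also gives \eqref{ratio}.
\end{proof}

\section{\textbf{Proof of Theorem \ref{main}}}

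Write $\Psi_E=\Psi(\varrho(E))$ and $\mathcal G=\{E:\Psi_E<\infty\}$. Since $\varrho$ pushes $dN$ to Lebesgue measure, the complement of $\mathcal G$ is $dN$-null. It is therefore $\mu^0_\theta$-null for almost every $\theta$. For $E\in\mathcal G$ all solutions are bounded. By (S2), for almost every $\theta$,
$$
d\mu^0_\theta=1_{\mathcal G}f(E,\theta)\,dE .
$$
Consequently $dN=1_{\mathcal G}\bar f(E)\,dE$, where $\bar f=\int f\,d\theta$.

By Proposition \ref{density}, $f\le C\sup\|B\|^2$ and $\bar f\ge c\int\|B\|^2$ almost everywhere on $\mathcal G\times\T^d$. Also, \eqref{ratio} implies $\sup\|B\|^2\le C\Psi_E$. Hence
$$
f^3\le C\Psi_E\bar f^{\,2},\qquad f\le C\Psi_E .
$$
On the set where $f>t$, these inequalities give $\Psi_E>t/C$ and $f\le C(\Psi_E/t)^{1/2}\bar f$. So for almost every $\theta$ and all $t>0$,
$$
\int_{\{E\in\mathcal G:\,f(E,\theta)>t\}}f\,dE\le C\int_{\{\Psi_E>t/C\}}\Big(\frac{\Psi_E}t\Big)^{1/2}dN=C\int_{\{\Psi>t/C\}}\Big(\frac{\Psi(x)}t\Big)^{1/2}dx\le\frac Ct,
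$$
where the last step uses \eqref{weak}. Thus $\mu^0_\theta(X)\le t|X|+C/t$ for every Borel set $X$. Optimizing over $t$ gives $\mu^0_\theta(X)\le C|X|^{1/2}$.

This holds for a dense set of phases, with one constant. By (S1), it holds for all $\theta$ when $X$ is open. By outer regularity of Lebesgue measure, it then holds for all Borel sets. Finally, $\mu_\theta=\mu^0_\theta+\mu^0_{\theta+\alpha}$. \qed

\section{\textbf{Proof of Theorem \ref{sharp}}}

By \eqref{type}, there is an infinite set $\mathcal K\subset\Z^d$ on which $\nt{k\cdot\alpha}\le C|k|^{-\tau}$. In this section constants may depend on $\alpha,\tau,q$ and $s$. Both constructions take place at the top of the spectrum.

\subsection{The critical order}
Let $s=2\tau$, and write $\psi^\pm=\psi(\cdot\pm\alpha)$. For a smooth $\psi>0$ on $\T^d$, set
$$
V_\psi=2-\frac{\psi^++\psi^-}\psi,\qquad\Gamma(\psi)=\frac{\psi(0)^2}{\int\psi^2}.
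$$
Then $\psi_n=\psi(n\alpha)$ is a positive solution of $H_{V_\psi,\alpha,0}u=2u$. For a potential $V$, let $M(V)=\sup_I\mu^0_0(I)|I|^{-1/2}$, the supremum being over bounded open intervals.

\begin{Lemma}\label{lower}
$M(V_\psi)\ge c\,\Gamma(\psi)$.
\end{Lemma}

\begin{proof}
Let $H=H_{V_\psi,\alpha,0}$, and let $u_n=\psi_n\chi_n$ with $\chi$ real and finitely supported. Then
$$
\langle u,(2-H)u\rangle=\sum_n\psi_n\psi_{n+1}(\chi_{n+1}-\chi_n)^2 .
$$
In particular $H\le2$. Take $\chi_n=\max(0,1-|n|/L)$ and $z=2+L^{-2}$. For large $L$, unique ergodicity gives $\langle u,(z-H)u\rangle\le CL^{-1}\int\psi^2$. A dyadic decomposition gives $\int(z-E)^{-1}d\mu_0^0(E)\le CM(V_\psi)L$. By the Cauchy--Schwarz inequality, $u_0^2=\psi(0)^2$ is at most the product of these two quantities.
\end{proof}

The next lemma uses the correctors of two-scale homogenization; compare \cite{ko}.

\begin{Lemma}\label{twoscale}
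Let $\psi>0$ and $0\le\zeta\le2$ be smooth, with $\int\zeta\psi^2=\int\psi^2$. Let $0<a\le\frac12$. For each large $k\in\mathcal K$ there is a smooth $\psi'>0$ such that, uniformly on $\T^d$ as $|k|\to\infty$,
$$
\psi'/\psi=1+a\cos2\pi k\cdot\theta+o(1),
$$
$$
|D^r(V_{\psi'}-V_\psi)|\le(Ca\zeta+o(1))|k|^{r-s}\qquad(0\le r\le s+1).
$$
The constant $C$ does not depend on $\psi$, $\zeta$ or $a$.
\end{Lemma}

\begin{proof}
Put $\omega=\psi\psi^+$ and $\mathcal L\chi=\omega(\chi^+-\chi)-\omega^-(\chi-\chi^-)$. A direct computation gives
$$
V_{\psi\chi}-V_\psi=-\frac{\mathcal L\chi}{\psi^2\chi}.
$$
Since $\alpha$ is Diophantine, $\chi^+-\chi=\varphi$ has a smooth solution for every smooth $\varphi$ of mean zero. Using this twice, we see that the same is true of $\mathcal L\chi=\varphi$.

Let $\sigma_0=(\int\omega^{-1})^{-1}$ and $\sigma=\sigma_0/\int\psi^2$. Then $\sigma\le1$, because $\sigma_0\le\int\omega\le\int\psi^2$. Choose smooth $\chi_1$ and $\chi_2$ with
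$$
\omega(\chi_1^+-\chi_1+1)=\sigma_0,\qquad\mathcal L\chi_2+\omega\chi_1^+-\omega^-\chi_1^-+\tfrac12(\omega+\omega^-)=\sigma\zeta\psi^2 .
$$
The second equation is solvable: by the first one, both sides have mean $\sigma_0$.

Let $\delta\equiv k\cdot\alpha$ mod $1$, with $|\delta|=\nt{k\cdot\alpha}$. Put $\varphi(y)=1+a\cos2\pi y$ and $\psi'=\psi\chi$, where
$$
\chi=\varphi(y)+\delta\chi_1(\theta)\varphi'(y)+\delta^2\chi_2(\theta)\varphi''(y),\qquad y=k\cdot\theta .
$$
The shift $\theta\mapsto\theta\pm\alpha$ moves $y$ by $\pm\delta$. Expand $\mathcal L\chi$ in powers of $\delta$. The first-order term is $\delta\varphi'\,(\mathcal L\chi_1+\omega-\omega^-)=0$, and the second-order term is $\delta^2\sigma\zeta\psi^2\varphi''$. Hence
$$
V_{\psi'}-V_\psi=-\delta^2\sigma\zeta(\theta)\frac{\varphi''}{\varphi}(k\cdot\theta)+\delta^3\mathcal R_\delta(\theta,k\cdot\theta),
$$
where $\mathcal R_\delta$ stays bounded in every $C^r(\T^{d+1})$ as $\delta\to0$. The derivatives of $\varphi''/\varphi$ are $O(a)$, and $\delta^2\le C|k|^{-s}$. The estimate follows.
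\end{proof}

\begin{Lemma}\label{double}
For every smooth $\psi>0$ and every $\epsilon>0$ there is a smooth $\psi'>0$ with $\Gamma(\psi')\ge2\Gamma(\psi)$, such that $V_{\psi'}-V_\psi$ has norm at most $2\epsilon$ in both $C^s$ and $B^s_{\infty,q}$.
\end{Lemma}

\begin{proof}
Let $n$ be large. Starting from $\psi^{(0)}=\psi$, apply Lemma \ref{twoscale} $n$ times with $a=1/n$. At step $i$ we use a function $\zeta_i$, specified below, and a vector $k_i\in\mathcal K$ with $|k_i|\ge2|k_{i-1}|$. We take $k_i$ so large that the $o(1)$ terms are negligible. This produces functions $\psi^{(i)}$ with $\frac15\le\psi^{(i)}/\psi\le3$, and increments $W_i=V_{\psi^{(i)}}-V_{\psi^{(i-1)}}$. Each step multiplies $\Gamma$ by $(1+a)^2/(1+a^2/2)+o(1)$. So $\psi'=\psi^{(n)}$ satisfies $\Gamma(\psi')\ge2\Gamma(\psi)$.

Let $r=\lfloor s\rfloor+1$. The Littlewood--Paley piece of $W_i$ at frequency $2^m$ has sup norm at most
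$$
Ca\,2^{-ms}\min\big((2^m/|k_i|)^s,(|k_i|/2^m)^{r-s}\big).
$$
Hence $\|\sum_iW_i\|_{B^s_{\infty,q}}\le Cn^{1/q-1}$, which is small. If $s$ is not an integer, then $C^s=B^s_{\infty,\infty}\supset B^s_{\infty,q}$, and the choice $\zeta_i=1$ finishes the proof.

If $s$ is an integer, the derivatives of order less than $s$ are negligible. We control $S_i=D^s(W_1+\dots+W_i)$ by a stopping argument, in the spirit of the construction of bounded functions with prescribed lacunary coefficients \cite{sz}. The function $D^sW_{i+1}$ is bounded by $Ca$ and tends weakly to zero as $|k_{i+1}|\to\infty$. So we can arrange that
$$
\int|S_{i+1}|^2\le\int|S_i|^2+Ca^2,\qquad\text{whence}\qquad\int|S_i|^2\le C/n .
$$
If $n$ is large in terms of $\psi$ and $\epsilon$, Chebyshev's inequality shows that the open set $\{|S_i|<\epsilon\}$ carries more than half of the mass of $(\psi^{(i)})^2$. We may therefore take $\zeta_{i+1}$ supported in this set. Then
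$$
\|S_{i+1}\|_{C^0}\le\max(\|S_i\|_{C^0},\epsilon+Ca)+o(1),
$$
and so $\|S_n\|_{C^0}\le\frac32\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Start from $\psi=1$, for which $V_\psi=0$, and apply Lemma \ref{double} repeatedly. By Lemma \ref{lower}, the $i$-th potential satisfies $M\ge c2^i$. By (S1), $M$ is lower semicontinuous on $C^0$. So, if the successive increments are small enough, the limit $V$ has norm less than $\epsilon$ and satisfies $M(V)\ge c2^{i-1}$ for every $i$.
\end{proof}

\subsection{Below the critical order}
A first slowly varying term creates strong barriers, the mechanism behind \cite{bo}. We then isolate one well by a multi-scale argument at the edge of the spectrum, as in \cite{fsw}.

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
Let $\gamma=1-s/(2\tau)$. Take a large $k_1\in\mathcal K$, and write $T_j=\nt{k_j\cdot\alpha}^{-1}$. By Dirichlet's theorem and the Diophantine condition, we can choose $k_2,k_3,\dots$ with
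$$
|k_{j+1}|\le2T_j^2,\qquad T_j^2\le T_{j+1}\le T_j^C .
$$
Set
$$
\eta_j=\exp(-T_j^{\gamma/4}),\quad\epsilon_1=T_1^{\gamma-2},\quad\epsilon_{j+1}=\eta_j^{1/4},\quad\ell_1=\frac{T_1}{200},\quad\ell_{j+1}=\frac{T_j}{20}.
$$
Fix a smooth even function $\chi:\R\to[0,1]$ that equals $0$ on $[-\frac23,\frac23]$ and $1$ outside $(-1,1)$. For points $y_j\in\T$ to be chosen, put
$$
W_j(\theta)=\chi\big(T_j\nt{k_j\cdot\theta-y_j}/\ell_j\big),\qquad U_j=-\sum_{i\le j}\epsilon_iW_i,\qquad V=\lim_jU_j .
$$
We have $\|\epsilon_1W_1\|_{C^s}\le C\epsilon_1|k_1|^s\le CT_1^{-\gamma}$, and $\|W_{j+1}\|_{C^r}\le C_rT_j^{Cr}$ for every $r$. So $V\in C^\infty$, and $\|V\|_{C^s}<\epsilon$ if $k_1$ is large.

For a given phase $\theta$, let $\dist_j(n)=T_j\nt{k_j\cdot(\theta+n\alpha)-y_j}$. This is the distance from $n$ to a real arithmetic progression of step $T_j$, and $W_j(\theta+n\alpha)=\chi(\dist_j(n)/\ell_j)$. Let $E_j$ be the top of the spectrum for $U_j$, with $E_0=2$. Call $u$ a \emph{$j$-solution} if $H_{U,\alpha,\theta}u=Eu$ for some $\theta$, some $U\le U_j$ and some $E\ge E_{j-1}-\epsilon_j/2$. We choose the $y_j$ so that the following hold:
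\begin{enumerate}
\item[(A$_j$)] $E_j\ge E_{j-1}-\epsilon_j/4$.
\item[(B$_j$)] Every $j$-solution satisfies $|u_n|\le\eta_j\max_{|m-n|\le T_j}|u_m|$ whenever $\dist_j(n)\ge T_j/100$.
\end{enumerate}

Take $y_1=0$. The potential $U_1$ vanishes on $cT_1$ consecutive sites, so $E_1\ge2-CT_1^{-2}$. This gives (A$_1$). If $\dist_1(n)\ge T_1/100$, then a $1$-solution satisfies
$$
|u_{m+1}|+|u_{m-1}|\ge(2+\epsilon_1/2)|u_m|\quad\text{for }|m-n|\le T_1/200 .
$$
The maximum principle gives a decay factor $2\exp(-c\sqrt{\epsilon_1}\,T_1)\le\eta_1$. This is (B$_1$).

Assume (A$_j$) and (B$_j$). Let $u$ be given by (S3) for $U_j$ and $E_j$, at a phase $\theta_j$. It is a $j$-solution, so $\dist_j(0)<T_j/100$. With $\ell=\lfloor T_j/30\rfloor$, it follows from (B$_j$) that $|u_n|\le\eta_j$ for $|n|=\ell$ and $|n|=\ell+1$. Choose $y_{j+1}=k_{j+1}\cdot\theta_j$. Then $W_{j+1}(\theta_j+n\alpha)=0$ for $|n|\le\ell$. The test vector $u1_{[-\ell,\ell]}$ gives $E_{j+1}\ge E_j-2\eta_j^2$, which implies (A$_{j+1}$).

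Now let $u$ be a $(j+1)$-solution. By (A$_j$) it is also a $j$-solution. Suppose that $\dist_{j+1}(n)\ge T_j/10$. Then $W_{j+1}=1$ at all sites within $T_j/20$ of $n$. Among these sites choose $n_-<n<n_+$ with $\dist_j(n_\pm)\ge T_j/100$. The restriction of $H_{U,\alpha,\theta}$ to the sites strictly between $n_-$ and $n_+$ is at most $E_j-\epsilon_{j+1}\le E-\epsilon_{j+1}/2$. So its resolvent at $E$ has norm at most $2/\epsilon_{j+1}$, and (B$_j$) gives
\begin{equation}\label{decay}
|u_n|\le\frac2{\epsilon_{j+1}}\big(|u_{n_-}|+|u_{n_+}|\big)\le\eta_j^{1/2}\max_{|m-n|\le2T_j}|u_m| .
\end{equation}
If $\dist_{j+1}(n)\ge T_{j+1}/100$, we may iterate \eqref{decay} $\lfloor T_{j+1}/(400T_j)\rfloor$ times. This gives (B$_{j+1}$) and completes the induction.

Finally, let $E=\lim E_j$, the top of the spectrum for $V$, and let $u$ be given by (S3) for $V$ and $E$. Summing (A$_i$) over $i>j$ gives $E\ge E_j-\epsilon_{j+1}/2$. So $u$ is a $(j+1)$-solution for every $j$. As $|u_0|=\sup|u_n|=1$, \eqref{decay} forces $\dist_{j+1}(0)<T_j/10$. A second use of \eqref{decay} then gives
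$$
|u_n|\le\eta_j^{1/2}\quad\text{for }T_j/5\le|n|\le T_{j+1}/2 .
$$
These ranges cover all large $|n|$, and $\sum_jT_{j+1}\eta_j<\infty$. Thus $u\in\ell^2(\Z)$.
\end{proof}

\section{\textbf{Appendix}}

We prove the step used in Section 3. The error is measured in $\ell^p$ and the conjugacy in $\ell^1$. The small divisors are summed using their separation, following R\"ussmann \cite{ru}.

\begin{Proposition}\label{step}
For $1\le p<\infty$ there are $c_p,C_p>0$ with the following property. Let $0<\delta<1$ and $h>h'\ge0$, and assume that $\nt{k\cdot\alpha}\ge10\delta$ for $0<|k|\le2K$. Let $A$ be $\delta$-balanced, with $\det A\ge\frac12$ and $\|A\|\le5$. Let $F$ be a real matrix function on $\T^d$ with $\|F\|_{p,h}\le g\le c_p\delta$.

Then there are $k_*\in\Z^d$ with $|k_*|\le K$, and a real matrix function $Y$ on $\T^d$, such that $(I+Y)R_{k_*}$ conjugates $A+F$ to $\tilde A+\tilde F$, where $\tilde A$ is constant and
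$$
\|Y\|_{1,h}\le C_p\frac g\delta,\qquad\|\tilde A-e^{-\pi ik_*\cdot\alpha}A\|\le g,\qquad\|\tilde F\|_{p,h'}\le e^{h'K}\Big(2e^{-(h-h')K}+C_p\frac g\delta\Big)g .
$$
If $k_*\ne0$, then $A$ has type E and $\nt{\varrho(A)-k_*\cdot\alpha}\le\delta$.
\end{Proposition}

\begin{proof}
If $A$ has type E and $\nt{\varrho(A)-k\cdot\alpha}\le\delta$ for some $0<|k|\le K$, let $k_*$ be this $k$, which is unique. Otherwise let $k_*=0$. Write $F=(f_1,f_2)$, let $F^<$ be its truncation to $|k|\le K$, and put
$$
Z=\big(\widehat f_1(0),\ \widehat f_2(k_*)e^{2\pi ik_*\cdot\theta}\big).
$$
We solve
\begin{equation}\label{hom}
Y(\cdot+\alpha)A-AY=F^<-Z
\end{equation}
mode by mode.

\emph{Type E.} Here $A=(a,0)$. For $Y=(y_1,y_2)$, the left side of \eqref{hom} is
$$
\big(a(y_1(\cdot+\alpha)-y_1),\ \bar a\,y_2(\cdot+\alpha)-a\,y_2\big).
$$
The divisors of $y_1$ are at least $c\nt{k\cdot\alpha}$, for $k\ne0$. Those of $y_2$ are at least $c\nt{k\cdot\alpha-\varrho(A)}$, and $\nt{k\cdot\alpha-\varrho(A)}\ge\delta$ for $k\ne k_*$.

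In the other two types $Z=\widehat F(0)$, and for $0<|k|\le K$ we must invert the map $M\mapsto e^{2\pi ik\cdot\alpha}MA-AM$ on complex matrices. Its inverse has norm at most $C/\nt{k\cdot\alpha}$, for the following reasons.

\emph{Type H.} The matrix $A$ is symmetric. Its eigenvalues $\mu_1,\mu_2$ have the same sign and moduli in $[\frac1{10},5]$. The divisors are $e^{2\pi ik\cdot\alpha}\mu_r-\mu_{r'}$, of modulus at least $c\nt{k\cdot\alpha}$.

\emph{Type P.} The scalar part of $A$ has modulus at least $\frac12$, and $\|A^\circ\|\le\delta$. So the map is bounded below by $2\nt{k\cdot\alpha}-2\delta\ge\nt{k\cdot\alpha}$.

In all cases the solution is real. The points $k\cdot\alpha$ with $|k|\le K$ are $\delta$-separated. Hence, for each $y\in\T$, those numbers $\nt{k\cdot\alpha-y}^{-1}$ that are at most $1/\delta$ have $\ell^{p'}$ norm at most $C_p/\delta$, where $p'>1$ is the exponent dual to $p$. H\"older's inequality gives $\|Y\|_{1,h}\le C_pg/\delta$.

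By \eqref{hom}, $I+Y$ conjugates $A+F$ to $A+Z+F'$, where
$$
F'=(I+Y(\cdot+\alpha))^{-1}\big(F-F^<+FY-Y(\cdot+\alpha)Z\big).
$$
Thus $\|F'\|_{p,h'}\le(2e^{-(h-h')K}+C_pg/\delta)g$. Finally, $R_{k_*}$ conjugates $A+Z$ to the constant
$$
\tilde A=e^{-\pi ik_*\cdot\alpha}\big(A+(\widehat f_1(0),\widehat f_2(k_*))\big),
$$
and it multiplies the norm of $F'$ by at most $e^{h'K}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aj} A. Avila and S. Jitomirskaya, H\"older continuity of absolutely continuous spectral measures for one-frequency Schr\"odinger operators, Comm. Math. Phys. 301 (2011).

\bibitem{bo} J. Bourgain, On the spectrum of lattice Schr\"odinger operators with deterministic potential II, J. Anal. Math. 88 (2002).

\bibitem{cai} A. Cai, The absolutely continuous spectrum of finitely differentiable quasi-periodic Schr\"odinger operators, arXiv:2103.15525.

\bibitem{ccyz} A. Cai, C. Chavaudret, J. You and Q. Zhou, Sharp H\"older continuity of the Lyapunov exponent of finitely differentiable quasi-periodic cocycles, Math. Z. 291 (2019).

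\bibitem{clw} A. Cai, H. Lv and Z. Wang, Quantitative reducibility of $C^k$ quasi-periodic cocycles, Ergodic Theory Dynam. Systems (2025).

\bibitem{cm} C. Chavaudret and S. Marmi, Reducibility of quasiperiodic cocycles under a Brjuno--R\"ussmann arithmetical condition, J. Mod. Dyn. 6 (2012).

\bibitem{cw} C.-Q. Cheng and L. Wang, Destruction of Lagrangian torus for positive definite Hamiltonian systems, Geom. Funct. Anal. 23 (2013).

\bibitem{df} D. Damanik and J. Fillman, One-Dimensional Ergodic Schr\"odinger Operators I, II, Amer. Math. Soc., 2022 and 2024.

\bibitem{dg} D. Damanik and A. Gorodetski, An extension of the Kunz--Souillard approach to localization in one dimension and applications to almost-periodic Schr\"odinger operators, arXiv:1510.07349.

\bibitem{ds} E. Dinaburg and Ya. Sinai, The one-dimensional Schr\"odinger equation with a quasi-periodic potential, Funct. Anal. Appl. 9 (1975).

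\bibitem{el} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992).

\bibitem{fsw} J. Fr\"ohlich, T. Spencer and P. Wittwer, Localization for a class of one dimensional quasi-periodic Schr\"odinger operators, Comm. Math. Phys. 132 (1990).

\bibitem{amor} S. Hadj Amor, H\"older continuity of the rotation number for quasi-periodic co-cycles in $SL(2,\R)$, Comm. Math. Phys. 287 (2009).

\bibitem{he} M. Herman, Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Ast\'erisque 103--104 (1983).

\bibitem{jm} R. Johnson and J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982).

\bibitem{ko} S. M. Kozlov, Reducibility of quasiperiodic differential operators and averaging, Trudy Moskov. Mat. Obshch. 46 (1983).

\bibitem{lyz} X. Li, J. You and Q. Zhou, Exact local distribution of the absolutely continuous spectral measure, arXiv:2407.09278.

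\bibitem{ly} W. Liu and X. Yuan, H\"older continuity of the spectral measures for one-dimensional Schr\"odinger operator in exponential regime, arXiv:1311.0669.

\bibitem{mp} J. Moser and J. P\"oschel, An extension of a result by Dinaburg and Sinai on quasi-periodic potentials, Comment. Math. Helv. 59 (1984).

\bibitem{po} J. P\"oschel, KAM \`a la R, Regul. Chaotic Dyn. 16 (2011).

\bibitem{ru} H. R\"ussmann, On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus, Lecture Notes in Phys. 38, Springer, 1975.

\bibitem{sz} R. Salem and A. Zygmund, On a theorem of Banach, Proc. Natl. Acad. Sci. USA 33 (1947).

\bibitem{sw} M. Sun and X. Wang, H\"older continuity of spectral measures for the finitely differentiable quasi-periodic Schr\"odinger operators, Anal. Theory Appl. 36 (2020), 33--51.

\bibitem{wy} X. Wang and J. You, Admissible Fourier lengths, KAM reducibility, and spectral applications, arXiv:2609.11025.

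\bibitem{wz} Z. Wang and Q. Zhou, Square-root profiles and sharp Fourier decay of quasiperiodic spectral measures, arXiv:2610.18259.

\bibitem{zhao} X. Zhao, H\"older continuity of absolutely continuous spectral measure for multi-frequency Schr\"odinger operators, arXiv:2001.05121.

\end{thebibliography}

\end{document}
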